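\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}

\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\eps{\varepsilon}
\def\Id{\mathrm{Id}}
\def\cS{{\mathcal S}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\cZ{{\mathcal Z}}
\newcommand\ind[1]{\mathbf{1}_{\left\{#1\right\}}}
\newcommand{\steq}[1]{\stackrel{\text{\rm #1.}}{=}}

\title[The Stability Region of Slotted Aloha]{The Stability Region of Slotted Aloha with an Arbitrary Number of Users}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random Access; Interacting Queues; Stability Region; Collision Channel; Correlation Inequalities}
\subjclass[2020]{Primary: 60K25, 60J10; Secondary: 60E15, 68M20, 94A40}

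\begin{document}

\begin{abstract}
The stability of the slotted Aloha protocol with $N$ buffered users is investigated. In each time slot, user $i$ transmits with probability $p_i$ if its queue is not empty, and a packet gets through when it is the only one transmitted. A conjecture going back to the work of Tsybakov and Mikhailov (1979) and of Rao and Ephremides (1988) states that the set of arrival rates which can be stabilized by some choice of $(p_i)$ is, up to its boundary, the capacity region of the collision channel without feedback. In this paper we prove this conjecture for every $N$, for independent users with Bernoulli, Poisson or geometric arrivals, or with finite sums of such arrivals.

The main difficulty is that departures from different queues exclude each other, so that Harris' correlation inequality cannot be used. A comparison result is established instead: at equilibrium, the state left behind by a departing packet is stochastically larger than the state seen in an idle slot. It is obtained from a linear evolution equation which preserves a cone of subadditive test functions. It is also shown that, outside the capacity region, the backlog almost surely grows linearly, whatever the transmission probabilities.
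\end{abstract}

\maketitle

\hrule
\tableofcontents
\hrule

\bigskip

\section{Introduction}
The slotted version of the Aloha protocol of Abramson~\cite{Abramson} is the basic example of a random access algorithm. A set of $N{\geq}2$ users share a channel and time is divided into slots. User $i$ receives on average $\lambda_i$ packets per slot and stores them in an infinite buffer. When this buffer is not empty, the user transmits a packet with a fixed probability $p_i$. The packet leaves the system if nobody else transmits in the same slot. Otherwise there is a collision and all packets involved stay in their queues.

When no queue is empty, the throughput of user $i$ is
\[
r_i(p)\steq{def}p_i\prod_{j\neq i}(1-p_j).
\]
An empty queue can only help the other users. The system can therefore be stabilized when $\lambda{=}(\lambda_i)$ belongs to the set
\begin{equation}\label{defC}
\cC\steq{def}\left\{\lambda\in\R_+^N: \text{ for some } p\in(0,1)^N,\ \lambda_i<r_i(p) \text{ for all } i\right\}.
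\end{equation}
Its closure $\overline{\cC}$ is the set of $\lambda{\in}\R_+^N$ such that $\lambda{\leq}r(p)$ for some $p{\in}[0,1]^N$, inequalities between vectors being understood coordinatewise. Massey and Mathys~\cite{MM} have shown that $\overline{\cC}$ is the Shannon capacity region of the collision channel without feedback.

The question is whether anything can be gained beyond $\cC$. Users fall silent when their queues are empty, and these silent periods are not independent. If they had a tendency to alternate, the queues would provide some time sharing and larger rates could be sustained. The {\em Aloha stability conjecture} asserts that this does not happen: the closure of the {\em stability region}, the set of $\lambda$ for which some $p$ gives a stable system, is $\overline{\cC}$. It originates in Tsybakov and Mikhailov~\cite{TM} and Section~V of Rao and Ephremides~\cite{RE}. See Ephremides and Hajek~\cite{EH} for its place between queueing theory and information theory, and Xie et al.~\cite{XWW} for an account of its history.

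\subsection{Dominant Systems and Mean-Field Approximations}
The case of two users and the symmetric case are solved in Tsybakov and Mikhailov~\cite{TM}. A large part of the subsequent work uses dominant systems, in which some users keep transmitting when their queues are empty. This gives the bounds of Rao and Ephremides~\cite{RE} and of W.~Luo and Ephremides~\cite{LE99}. See also Kompalli and Mazumdar~\cite{KM} for bounds obtained with Lyapunov functions. For a fixed $p$, Szpankowski~\cite{Szp} has a necessary and sufficient condition for stability. It involves the stationary probabilities that several queues are empty simultaneously, and these are unknown in general. J.~Luo and Ephremides~\cite{LE06} have derived the conjecture from another one, on a property called sensitivity monotonicity.

A second approach treats the queues as if they were independent. If $\rho_i$ stands for the probability that queue $i$ is not empty, this leads to the fixed point equations
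\begin{equation}\label{MF}
\lambda_i=\rho_ip_i\prod_{j\neq i}(1-\rho_jp_j),\qquad 1\leq i\leq N.
\end{equation}
Bordenave et al.~\cite{BMP} have justified this approximation when $N$ goes to infinity and all rates and probabilities are of the order of $1/N$. The conjecture holds asymptotically in this regime.

\subsection{Correlation Inequalities}
The work closest to the present paper is Anantharam~\cite{Ana}. The conjecture is proved there for every $N$, for a specific model with {\em dependent} arrivals: the total number of new packets in a slot is geometric and they are allocated independently to the users. The stationary distribution, and some conditional distributions derived from it, are shown to have positive correlations by using the inequality of Harris~\cite{Harris}. The idea that the outer bound should come from the positive correlations of a conditional distribution is due to~\cite{Ana}, and we use it too.

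With independent arrivals, Harris' inequality does not apply. There is at most one departure per slot. Hence, given the current state, the increments of two non-empty queues are {\em negatively} correlated, and the dynamics does not preserve positive correlations, even for one step. To the best of our knowledge, no published result settles the conjecture for independent arrivals and a given $N{\geq}3$.

\subsection{Departure Instants and Idle Slots}
In this paper the users have independent arrivals which are Bernoulli, Poisson or geometric, or finite sums of such variables. There is no restriction on $N$ or on the rates. It is shown that
\begin{enumerate}
\item the system is stable for some $p{\in}(0,1)^N$ if and only if $\lambda{\in}\cC$;
\item if $\lambda{\notin}\overline{\cC}$ then, for any $p{\in}[0,1]^N$, the backlog almost surely grows linearly.
\end{enumerate}
Both results come from a single inequality. For a stable system, let $\pi$ be the distribution of the state in an {\em idle} slot, a slot in which nobody transmits. Let $\pi_k$ be the distribution of the state just after a departure from queue $k$, before the arrivals of the slot are added. We prove that
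\begin{equation}\label{intro-ineq}
\pi_k(f)\geq \pi(f)\quad\text{for any bounded nondecreasing function } f \text{ on } \N^N.
\end{equation}
For a single queue with Bernoulli arrivals the two sides are equal, in line with the discrete time version of Burke's theorem, see Hsu and Burke~\cite{HB}. If $1/t$ denotes the probability of an idle slot, $N$ applications of Relation~\eqref{intro-ineq} give
\begin{equation}\label{intro-poly}
\prod_{i=1}^N(1+\lambda_it)\leq t.
\end{equation}
The existence of a positive solution of~\eqref{intro-poly} is the polynomial test for membership in $\overline{\cC}$ of Xie et al.~\cite{XWW}.

To prove~\eqref{intro-ineq}, the function $f$ is embedded in a family of test functions indexed by batches of packets. This family is transformed by a linear iteration. At each step its stationary mean can only decrease, and a lower bound for this mean converges to $\pi(f)$. The point is to find a cone which is preserved by the iteration. The property of Aloha which makes this possible is the following one. When time is counted in idle slots, the only effect of a user on the others is to create additional slots, and the arrivals of these slots have the same distribution whoever has created them.

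\subsection*{Outline of the Paper}
Section~\ref{Mod-sec} presents the model and a change of time. Section~\ref{Aux-sec} defines the evolution of the test functions, the invariance of the cone is Theorem~\ref{ConeTheo}. Relation~\eqref{intro-ineq} is proved in Section~\ref{Dep-sec}, this is Theorem~\ref{DepTheo}. Section~\ref{Stab-sec} determines the stability region, Theorem~\ref{StabTheo}, and shows that Equations~\eqref{MF} always give an optimistic picture of the system. Section~\ref{Over-sec} is devoted to arrival rates outside $\overline{\cC}$, including the case when some transmission probabilities are equal to $1$.

\section{The Stochastic Model}\label{Mod-sec}
Throughout the paper $\N{=}\{0,1,\ldots\}$, $e_i$ is the $i$th unit vector and $|q|$ is the sum of the coordinates of $q{\in}\N^N$. The integral of $f$ with respect to a measure $\pi$ is $\pi(f)$, and $\|f\|$ is the uniform norm. We denote
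\[
b_i(q)=\ind{q_i>0},\qquad \chi_i(q)=\ind{q_i=0},\qquad q^{(i)}=q-b_i(q)e_i.
\]
The vector of the queue lengths at the beginning of slot $n$ is $Q(n)$. It satisfies
\begin{equation}\label{rec}
Q(n{+}1)=Q(n)-D(Q(n),\xi(n))+A(n),
\end{equation}
with
\[
D_i(q,\xi)=\xi_ib_i(q)\prod_{j\neq i}\left(1-\xi_jb_j(q)\right).
\]
The variables $\xi_i(n)$ are independent and Bernoulli with parameter $p_i$. The arrival vectors $A(n)$ are independent of them and are i.i.d.\ copies of a vector $A$.

\begin{assumption}\label{asm}
(Arrivals) The coordinates of $A$ are independent, and $\lambda_i{=}\E(A_i){>}0$. Each $A_i$ is a finite sum of independent random variables whose distributions are Bernoulli, Poisson or geometric on $\{0,1,\ldots\}$.
\end{assumption}
This assumption is in force in the whole paper. The system is said to be {\em stable} when the Markov chain $(Q(n))$ has an invariant probability on $\N^N$.

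\subsection*{Partial Batches}
Write $A_i{=}X_{i,1}{+}\cdots{+}X_{i,k_i}{+}Y_i$, where the variables $X_{i,j}$ are Bernoulli or geometric and $Y_i$ is Poisson, possibly with parameter $0$. Let $\cF$ be the set of distributions on $\N^N$ which are obtained from that of $A$ by deleting some of the terms $X_{i,j}$ and by lowering some of the Poisson parameters. We write $I{\in}\cF$ when the distribution of the random vector $I$ is in $\cF$. In particular $A{\in}\cF$.

\begin{lemma}\label{lem-batch}
If $I{\in}\cF$, then
\begin{enumerate}
\item[(a)] there is a random vector $J$ with values in $\N^N$, independent of $I$, such that $I{+}J$ has the distribution of $A$;
\item[(b)] for any $i$, the distribution of $I^{(i)}$ is a mixture of elements of $\cF$.
\end{enumerate}
\end{lemma}
\begin{proof}
For~(a), take the sum of the deleted terms and of Poisson variables with the missing parameters. For~(b), only the $i$th coordinate has to be considered, since the coordinates are independent. Write it as $X_1{+}\cdots{+}X_k{+}Y$. Conditionally on the event that $X_j$ is the first non-zero term, $I_i{-}1$ is distributed as $X_{j+1}{+}\cdots{+}X_k{+}Y$ if $X_j$ is Bernoulli, and as $X_{j}{+}\cdots{+}X_k{+}Y$ if $X_j$ is geometric. On the event that all the $X_j$ are zero, represent $Y$ as the number of points in $[0,a]$ of a Poisson process with rate $1$. Conditionally on the first point $T$ of this process, $(Y{-}1)^+$ is Poisson with parameter $(a{-}T)^+$.
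\end{proof}

\subsection*{Monotonicity}
Let $\overline{\N}{=}\N{\cup}\{\infty\}$. Relation~\eqref{rec} defines a Markov chain on the countable compact space $\overline{\N}^N$, and the set of infinite coordinates does not change with time. The transition probabilities are weakly continuous functions of $(p,q)$.

The mapping $q{\mapsto}q{-}D(q,\xi)$ is nondecreasing. Indeed, let $q{\leq}q'$. The inequality for the $i$th coordinates is clear if $q_i{=}0$ or $q_i{<}q'_i$, and, if $q_i{=}q_i'{>}0$, it follows from $D_i(q',\xi){\leq}D_i(q,\xi)$.

The construction of Loynes~\cite{Loynes} can therefore be used. Extend $(\xi(n),A(n))$ to $n{\in}\mathbb{Z}$. The state at time $n$ of the system started empty at time $-k$ increases, as $k$ goes to infinity, to a stationary solution $Q^*(n){\in}\overline{\N}^N$ of~\eqref{rec}. Its distribution $\nu_p$ is invariant, and it is the limit of the distribution of $Q(n)$ when $Q(0){=}0$. The event $\{Q^*_i(0){=}\infty\}$ is invariant under the shift of an i.i.d.\ sequence. Consequently, the set of infinite coordinates is deterministic under $\nu_p$.

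\subsection*{A Change of Time}
From now on and until the end of Section~\ref{Stab-sec}, $p{\in}(0,1)^N$. In Section~\ref{Over-sec} we will need systems in which some users are saturated. For this reason, until the end of Section~\ref{Dep-sec}, we allow $N{=}1$ and we add an external source of collisions, which transmits in each slot, independently, with probability $1{-}1/c$, for some $c{\geq}1$. The original model is the case $c{=}1$. Define
\[
x_i=\frac{p_i}{1-p_i},\qquad M=c\prod_{i=1}^N(1+x_ib_i),\qquad m=M-\sum_{i=1}^Nx_ib_i.
\]
In state $q$, the slot is idle with probability $1/M(q)$, there is a departure from queue $i$ with probability $x_ib_i(q)/M(q)$, and there is no departure with probability $m(q)/M(q)$. By expanding the product, one sees that
\begin{equation}\label{mon}
m\geq 1\quad\text{and}\quad m \text{ is nondecreasing.}
\end{equation}
For $\alpha{\in}\N^N$ and a function $f$ on $\N^N$, introduce the operators
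\begin{gather*}
U_\alpha f(q)=f(q{+}\alpha),\qquad \Delta_\alpha=U_\alpha-\Id,\qquad \Delta_i=\Delta_{e_i},\\
K=\E(U_A),\qquad G=K-\Id,\\
S_if(q)=b_i(q)f\left(q^{(i)}\right),\qquad \cS f=mf+\sum_{i=1}^Nx_iS_if.
\end{gather*}
The transition operator of $(Q(n))$ is $f{\mapsto}\cS Kf/M$. Since $S_iU_{e_i}f{=}b_if$, one has
\begin{equation}\label{defL}
Lf\steq{def}\cS Kf-Mf=\cS Gf-\sum_{i=1}^Nx_iS_i\Delta_if.
\end{equation}
This is the generator of the process in which slots occur at rate $M$, so that idle slots occur at rate $1$. We fix $\eps{>}0$ such that $\eps(\|M\|{+}x_1{+}\cdots{+}x_N){<}1$. Then
\begin{equation}\label{defP}
P\steq{def}\Id+\eps L\quad\text{and}\quad P_0\steq{def}P-\eps\sum_{i=1}^Nx_i\chi_i\,\Id
\end{equation}
map nonnegative functions to nonnegative functions, and $P$ is a Markov kernel.

If $(Q(n))$ has an invariant probability $\Pi$ on $\N^N$, define
\begin{equation}\label{defpi}
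t=\frac{1}{\Pi(1/M)}\quad\text{and}\quad \pi(f)=t\,\Pi(f/M).
\end{equation}
The probability of an idle slot is $1/t$, and $\pi$ is the distribution of the state given that the slot is idle. One has $\pi(M){=}t$, and $\pi(Lf){=}0$ for any bounded $f$.

No moment of $\Pi$ is assumed to be finite. The following standard fact is used instead.
\begin{lemma}\label{lem-incr}
If $X_0$ and $X_1$ are real random variables with the same distribution and $(X_1{-}X_0)^-$ is integrable, then $X_1{-}X_0$ is integrable with mean $0$.
\end{lemma}
\begin{proof}
Let $\phi_a$ be the projection on $[-a,a]$. The variable $\phi_a(X_1){-}\phi_a(X_0)$ has mean $0$ and lies between ${-}(X_1{-}X_0)^-$ and $(X_1{-}X_0)^+$. When $a$ goes to infinity, Fatou's lemma gives the integrability, and dominated convergence gives the mean.
\end{proof}

\begin{lemma}\label{lem-erg}
If the system is stable, then $\pi(\{0\}){>}0$ and $P^nf(0)$ converges to $\pi(f)$ for any bounded function $f$.
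\end{lemma}
\begin{proof}
Lemma~\ref{lem-incr}, applied to $Q_i(0)$ and $Q_i(1)$ at equilibrium, gives $\lambda_i{=}\Pi(x_ib_i/M)$, hence $\lambda_i{\leq}p_i{<}1$. Therefore $\P(A{=}0){>}0$ and, for the kernel $P$, the state $0$ can be reached from every state. As $\pi$ is invariant for $P$, the class of $0$ is the only positive recurrent class and $\pi$ is its invariant probability. It is aperiodic since $P(0,0){>}0$.
\end{proof}

\section{An Auxiliary Evolution Equation}\label{Aux-sec}
The results of this section are algebraic, stability is not assumed.

\subsection*{An Informal Description of the Test Functions}
Suppose that a departure from queue $i$ which leaves the system in state $q$ earns a reward $\theta_{e_i}(q)$, and that each slot earns a reward $H(q)$, where $q$ is the state just before the arrivals. We want a lower bound on the mean reward per slot. If there is a function $V$ such that $\theta_{e_i}{=}\Delta_iV$ and $H{=}F{-}GV$, with $F$ constant, then the terms in $V$ telescope and the mean reward is $F$. In general there is no such $V$. We will instead attach a reward $\theta_\alpha(q)$ to the removal of a whole batch $\alpha$, from $q{+}\alpha$ to $q$, in such a way that removing it in two steps earns at least as much as removing it at once. The function $F$ will not be constant, its increments will be used to pay for this lack of additivity. The precise definitions are as follows.

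\begin{definition}
A {\em test pair} $(F,\theta)$ consists of a bounded function $F$ on $\N^N$ and of functions $\theta_\alpha$ on $\N^N$, $\alpha{\in}\N^N$, such that $\|\theta_\alpha\|{\leq}C|\alpha|$ for some constant $C$. For $\alpha$, $\gamma{\in}\N^N$ and an integrable random vector $I$ with values in $\N^N$, the associated functions are
\begin{align*}
H&=F-\E(\theta_A), &\tau_{\alpha,\gamma}&=\theta_\alpha+U_\alpha\theta_\gamma-\theta_{\alpha+\gamma},\\
v_\alpha&=G\theta_\alpha+\Delta_\alpha H, & z_\alpha[I]&=\Delta_\alpha F-\E(\tau_{\alpha,I}).
\end{align*}
The pair is {\em positive} if $\tau_{\alpha,\gamma}{\geq}0$ and $z_\alpha[I]{\geq}0$ for all $\alpha$, $\gamma{\in}\N^N$ and all $I{\in}\cF$.
\end{definition}
Note that $\theta_0{=}0$, and that $z_\alpha[I]$ is a deterministic function, which depends in an affine way on the distribution of $I$. All expected values converge uniformly in the state, by the bound on $\|\theta_\alpha\|$.

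Let $m_\alpha$ be the function $\Delta_\alpha m$, and define the operator
\begin{equation}\label{defB}
B_\alpha f=m_\alpha U_\alpha f+\sum_{i:\alpha_i>0}x_i\chi_iU_{\alpha-e_i}f.
\end{equation}
It describes the additional slots due to the presence of the batch $\alpha$. By Relation~\eqref{mon}, it maps nonnegative functions to nonnegative functions. The evolution of a test pair is defined by
\begin{equation}\label{evol}
\begin{cases}
\dot F=LF,\\[1mm]
\displaystyle\dot\theta_\alpha=L\theta_\alpha+\sum_{i=1}^Nx_i\chi_i\left(\theta_{\alpha^{(i)}}-\theta_\alpha\right)-B_\alpha H.
\end{cases}
\end{equation}
The operators $B_\alpha$ are uniformly bounded and $B_0{=}0$, hence $(\dot F,\dot\theta)$ is a test pair. Any function associated with it is denoted with a dot. All these functions are linear in the pair.

\begin{theorem}(Invariance of the Cone)\label{ConeTheo}
If $(F,\theta)$ is a positive test pair, then so is $(F{+}\eps\dot F,\theta{+}\eps\dot\theta)$.
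\end{theorem}

\subsection{Commutation Relations}
A function is identified with the operator of multiplication by this function, and $[T,T']{=}TT'{-}T'T$.

\begin{lemma}\label{lem-comm}
For $\alpha$, $\gamma{\in}\N^N$ and $1{\leq}i{\leq}N$,
\begin{align}
B_{\alpha+\gamma}&=U_\alpha B_\gamma+B_\alpha U_\gamma,\label{c0}\\
[U_\alpha,L]&=B_\alpha G+\sum_{j=1}^Nx_j\chi_j\left(U_{\alpha^{(j)}}-U_\alpha\right),\label{c1}\\
[L,S_i]&=\cS\chi_i\,\E\left(\ind{A_i>0}U_{A-e_i}\right)+S_im_{e_i}G-x_iS_i\chi_i,\label{c2}\\
[L,\cS]&=\cS\,\E(B_A)-\sum_{j=1}^Nx_jS_j\left(B_{e_j}-m_{e_j}\Delta_j\right).\label{c3}
\end{align}
\end{lemma}
\begin{proof}
The operators $U_\alpha$ commute with each other, and so do the $S_i$. From the definitions,
\[
[U_\alpha,S_i]=\ind{\alpha_i>0}\chi_iU_{\alpha-e_i},\qquad [U_\alpha,m]=m_\alpha U_\alpha,\qquad [m,S_i]=S_im_{e_i}.
\]
Consequently $[U_\alpha,\cS]{=}B_\alpha$, which gives~\eqref{c0}, and $[\cS,S_i]{=}S_im_{e_i}$. With the second expression of $L$ in~\eqref{defL},
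\begin{align*}
[U_\alpha,L]&=[U_\alpha,\cS]G-\sum_jx_j[U_\alpha,S_j]\Delta_j,\\
[L,S_i]&=\cS[G,S_i]+[\cS,S_i]G-x_iS_i[\Delta_i,S_i],\\
[L,\cS]&=\cS[G,\cS]-\sum_jx_j\left(S_j[\Delta_j,\cS]+[S_j,\cS]\Delta_j\right).
\end{align*}
Relations~\eqref{c1}, \eqref{c2} and~\eqref{c3} follow by substitution.
\end{proof}

\subsection{Evolution Equations for the Associated Functions}
\begin{prop}\label{prop-evol}
For any test pair,
\begin{multline}\label{dtau}
\dot\tau_{\alpha,\gamma}=L\tau_{\alpha,\gamma}+\sum_{i:\alpha_i>0}x_i\chi_i\left(\tau_{\alpha^{(i)},\gamma}-\tau_{\alpha,\gamma}\right)\\
+\sum_{i:\alpha_i=0}x_i\chi_i\left(\tau_{\alpha,\gamma^{(i)}}-\tau_{\alpha,\gamma}\right)+B_\alpha v_\gamma
\end{multline}
and, for $I{\in}\cF$,
\begin{multline}\label{dz}
\dot z_\alpha[I]=Lz_\alpha[I]+\sum_{i:\alpha_i>0}x_i\chi_i\left(z_{\alpha^{(i)}}[I]-z_\alpha[I]\right)\\
+\sum_{i:\alpha_i=0}x_i\chi_i\left(z_\alpha[I^{(i)}]-z_\alpha[I]\right)+B_\alpha\left(GF-\E(v_I)\right).
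\end{multline}
\end{prop}
\begin{proof}
We collect the contributions of the three terms of~\eqref{evol} to
$\dot\tau_{\alpha,\gamma}{=}\dot\theta_\alpha{+}U_\alpha\dot\theta_\gamma{-}\dot\theta_{\alpha+\gamma}$.
By Relation~\eqref{c1}, the first term gives
\[
L\tau_{\alpha,\gamma}+B_\alpha G\theta_\gamma+\sum_ix_i\chi_i\left(U_{\alpha^{(i)}}\theta_\gamma-U_\alpha\theta_\gamma\right).\tag{a}
\]
Since $\chi_i(q{+}\alpha){=}\ind{\alpha_i=0}\chi_i(q)$, the second one gives
\[
\sum_ix_i\chi_i\left(\theta_{\alpha^{(i)}}-\theta_\alpha+\ind{\alpha_i=0}U_\alpha\left(\theta_{\gamma^{(i)}}-\theta_\gamma\right)-\theta_{(\alpha+\gamma)^{(i)}}+\theta_{\alpha+\gamma}\right).\tag{b}
\]
By Relation~\eqref{c0}, the third one gives
\[
-B_\alpha H-U_\alpha B_\gamma H+B_{\alpha+\gamma}H=B_\alpha\Delta_\gamma H.\tag{c}
\]
The terms with $B_\alpha$ in~(a) and~(c) add up to $B_\alpha v_\gamma$. If $\alpha_i{>}0$, then $(\alpha{+}\gamma)^{(i)}{=}\alpha^{(i)}{+}\gamma$, and the total coefficient of $x_i\chi_i$ in the sums of~(a) and~(b) is $\tau_{\alpha^{(i)},\gamma}{-}\tau_{\alpha,\gamma}$. If $\alpha_i{=}0$, then $\alpha^{(i)}{=}\alpha$ and $(\alpha{+}\gamma)^{(i)}{=}\alpha{+}\gamma^{(i)}$, and this coefficient is $\tau_{\alpha,\gamma^{(i)}}{-}\tau_{\alpha,\gamma}$. Equation~\eqref{dtau} is proved.

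Relation~\eqref{c1} also shows that
\[
\Delta_\alpha\dot F=L\Delta_\alpha F+\sum_{i:\alpha_i>0}x_i\chi_i\left(\Delta_{\alpha^{(i)}}F-\Delta_\alpha F\right)+B_\alpha GF.
\]
One gets Equation~\eqref{dz} by subtracting the expected value of~\eqref{dtau} with $\gamma{=}I$.
\end{proof}

\subsection{An Exchange of Two Batches}
It remains to find the signs of the last terms of Equations~\eqref{dtau} and~\eqref{dz}. The second identity of the next lemma is the key step of the paper.

\begin{lemma}\label{lem-exch}
For any test pair and $\gamma{\in}\N^N$,
\begin{equation}\label{ex1}
v_\gamma=z_\gamma[A]+\E(\tau_{A,\gamma}).
\end{equation}
Let $I{\in}\cF$, let $I'$ be a copy of $I$ and let $J$ be as in Lemma~\ref{lem-batch}, the vectors $I$, $I'$ and $J$ being independent. Then
\begin{equation}\label{ex2}
GF-\E(v_I)=\E\left(U_{I'}z_J[I]+\tau_{I',J}\right).
\end{equation}
\end{lemma}
\begin{proof}
By definition of $H$,
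\[
v_\gamma=\Delta_\gamma F+\E\left(\theta_A+U_A\theta_\gamma-\theta_\gamma-U_\gamma\theta_A\right)=\Delta_\gamma F+\E\left(\tau_{A,\gamma}-\tau_{\gamma,A}\right),
\]
which is Relation~\eqref{ex1}. In this identity, replace $A$ by $I'{+}J$ and integrate with respect to $\gamma{=}I$. Since $(I,I',J)$ and $(I',I,J)$ have the same distribution,
\[
\E(v_I)=\E\left(\Delta_IF+\tau_{I'+J,I}-\tau_{I,I'+J}\right)=\E\left(\Delta_{I'}F+\tau_{I'+J,I}-\tau_{I',J+I}\right).
\]
For $\alpha$, $\gamma$, $\delta{\in}\N^N$, one has
\[
\tau_{\alpha+\gamma,\delta}-\tau_{\alpha,\gamma+\delta}=U_\alpha\tau_{\gamma,\delta}-\tau_{\alpha,\gamma},
\]
both sides being equal to $\theta_{\alpha+\gamma}{+}U_{\alpha+\gamma}\theta_\delta{-}\theta_\alpha{-}U_\alpha\theta_{\gamma+\delta}$. Hence
\[
\E(v_I)=\E\left(\Delta_{I'}F+U_{I'}\tau_{J,I}-\tau_{I',J}\right).
\]
On the other hand, $GF{=}\E(\Delta_{I'+J}F){=}\E(\Delta_{I'}F{+}U_{I'}\Delta_JF)$. Take the difference and integrate first with respect to $I$, which is independent of $(I',J)$. This gives Relation~\eqref{ex2}.
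\end{proof}

\begin{proof}[Proof of Theorem~\ref{ConeTheo}]
Let $(F,\theta)$ be positive and $I{\in}\cF$. Lemma~\ref{lem-exch} shows that $v_\gamma{\geq}0$ and $GF{-}\E(v_I){\geq}0$. Lemma~\ref{lem-batch}~(b) shows that $z_\alpha[I^{(i)}]{\geq}0$. With the operator $P_0$ of~\eqref{defP}, Proposition~\ref{prop-evol} gives
\[
\tau_{\alpha,\gamma}+\eps\dot\tau_{\alpha,\gamma}=P_0\tau_{\alpha,\gamma}+\eps\sum_{i:\alpha_i>0}x_i\chi_i\tau_{\alpha^{(i)},\gamma}+\eps\sum_{i:\alpha_i=0}x_i\chi_i\tau_{\alpha,\gamma^{(i)}}+\eps B_\alpha v_\gamma
\]
and
\begin{multline*}
z_\alpha[I]+\eps\dot z_\alpha[I]=P_0z_\alpha[I]+\eps\sum_{i:\alpha_i>0}x_i\chi_iz_{\alpha^{(i)}}[I]\\+\eps\sum_{i:\alpha_i=0}x_i\chi_iz_\alpha[I^{(i)}]+\eps B_\alpha\left(GF-\E(v_I)\right).
\end{multline*}
All terms of the right-hand sides are nonnegative. The theorem is proved.
\end{proof}

\section{The State of the System after a Departure}\label{Dep-sec}
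In this section the system is stable, and $t$ and $\pi$ are defined by Relation~\eqref{defpi}. The distribution $\pi_k$ of the introduction is given by
\[
\pi_k(f)=\frac{1}{\lambda_k}\Pi\left(\frac{x_kS_kf}{M}\right)=\frac{x_k\pi(S_kf)}{\lambda_kt}.
\]
Relation~\eqref{intro-ineq} is therefore the following statement.

\begin{theorem}(Departure Inequality)\label{DepTheo}
If the system is stable then, for $1{\leq}k{\leq}N$ and any bounded nondecreasing function $f$ on $\N^N$,
\begin{equation}\label{dep}
x_k\,\pi(S_kf)\geq\lambda_kt\,\pi(f).
\end{equation}
The inequality is strict if $f(e_j){>}f(0)$ for some $j{\neq}k$.
\end{theorem}

The {\em reward rate} of a test pair is the bounded function
\begin{equation}\label{defW}
W\steq{def}\cS H+\sum_{i=1}^Nx_iS_i\theta_{e_i}.
\end{equation}
We show that, for positive pairs, $\pi(W)$ does not increase along the evolution and that it is bounded below in terms of $F$.

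\subsection{The Variation of the Reward Rate}
\begin{prop}\label{prop-W}
For any test pair, $LW{-}\dot W{=}R$, where
\begin{equation}\label{defR}
R\steq{def}\sum_{i=1}^Nx_iS_i\left(m_{e_i}v_{e_i}\right)+\sum_{i=1}^Nx_i\,\cS\left(\chi_i\,\E\left(\ind{A_i>0}\tau_{A-e_i,e_i}\right)\right).
\end{equation}
If the pair is positive, all terms of $R$ are nonnegative.
\end{prop}
\begin{proof}
By Relations~\eqref{c2} and~\eqref{c3},
\begin{multline*}
LW=\cS\left(LH+\E(B_A)H+\sum_ix_i\chi_i\,\E\left(\ind{A_i>0}U_{A-e_i}\theta_{e_i}\right)\right)\\
+\sum_ix_iS_i\left(L\theta_{e_i}-x_i\chi_i\theta_{e_i}-B_{e_i}H+m_{e_i}\left(G\theta_{e_i}+\Delta_iH\right)\right).
\end{multline*}
Since $\theta_0{=}0$, Equations~\eqref{evol} give
\begin{align*}
\dot\theta_{e_i}&=L\theta_{e_i}-x_i\chi_i\theta_{e_i}-B_{e_i}H,\\
\dot H&=LH+\E(B_A)H-\sum_ix_i\chi_i\,\E\left(\ind{A_i>0}\left(\theta_{A-e_i}-\theta_A\right)\right).
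\end{align*}
The identity is obtained by subtracting $\dot W{=}\cS\dot H{+}\sum_ix_iS_i\dot\theta_{e_i}$ from $LW$. The last assertion follows from Relations~\eqref{mon} and~\eqref{ex1}.
\end{proof}

\subsection{A Lower Bound for the Reward Rate}
\begin{prop}\label{prop-low}
For any positive test pair, $\pi(W){\geq}tF(0)$.
\end{prop}
\begin{proof}
Define $V(q){=}\theta_q(0)$. Since $|V(q)|{\leq}C|q|$, the function $LV$ is well defined. For $q$, $\alpha{\in}\N^N$,
\begin{equation}\label{eqV}
\tau_{q,\alpha}(0)=\theta_\alpha(q)-\Delta_\alpha V(q).
\end{equation}
With $\alpha{=}e_i$, this gives $\theta_{e_i}{\geq}\Delta_iV$. With $\alpha{=}A$, it gives
\[
H(q)=F(q)-\E\left(\tau_{q,A}(0)\right)-GV(q)=F(0)+z_q[A](0)-GV(q),
\]
hence $H{\geq}F(0){-}GV$. As $\cS 1{=}M$, Relations~\eqref{defW} and~\eqref{defL} yield
\[
W\geq F(0)M-LV.
\]
Recall that $\pi(M){=}t$. It is thus enough to prove that $\pi(LV){=}0$.

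Let $(X_0,X_1)$ be one step of the Markov chain with kernel $P$ and initial distribution $\pi$. This step consists of at most one departure, followed by at most one batch of arrivals. A departure from queue $i$ changes $V$ by at least ${-}\|\theta_{e_i}\|$, since $\Delta_iV{\leq}\theta_{e_i}$. For the arrivals, Relation~\eqref{eqV} and the positivity of the pair show that, for any $q$,
\[
\E\left(|\Delta_AV(q)|\right)\leq C\,\E(|A|)+\E\left(\tau_{q,A}(0)\right)\leq C\,\E(|A|)+2\|F\|.
\]
The negative part of $V(X_1){-}V(X_0)$ is therefore integrable. By Lemma~\ref{lem-incr}, this variable is integrable and $\eps\pi(LV){=}\E(V(X_1){-}V(X_0)){=}0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{DepTheo}]
Consider the test pair
\[
F^0=\lambda_kf,\qquad \theta^0_\alpha=\alpha_kf,\quad \alpha\in\N^N.
\]
Its associated functions are
\[
H^0=0,\quad W^0=x_kS_kf,\quad \tau^0_{\alpha,\gamma}=\gamma_k\Delta_\alpha f,\quad z^0_\alpha[I]=\left(\lambda_k-\E(I_k)\right)\Delta_\alpha f.
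\]
It is positive, because $f$ is nondecreasing and $\E(I_k){\leq}\lambda_k$ for $I{\in}\cF$. Define by induction
\[
(F^{n+1},\theta^{n+1})=(F^n+\eps\dot F^n,\theta^n+\eps\dot\theta^n),
\]
so that $F^n{=}\lambda_kP^nf$, with $P^n$ the $n$th power of $P$. By Theorem~\ref{ConeTheo}, all these pairs are positive. Since $W^n$ is bounded, $\pi(LW^n){=}0$, and Proposition~\ref{prop-W} gives
\[
\pi(W^{n+1})=\pi(W^n)-\eps\pi(R^n)\leq\pi(W^n).
\]
With Proposition~\ref{prop-low}, one obtains, for $n{\geq}1$,
\[
x_k\pi(S_kf)-\eps\pi(R^0)=\pi(W^1)\geq\pi(W^n)\geq\lambda_kt\,P^nf(0).
\]
By Lemma~\ref{lem-erg}, the right-hand side converges to $\lambda_kt\,\pi(f)$. Relation~\eqref{dep} is proved.

For the strict inequality, keep only the $k$th term of the second sum in~\eqref{defR}:
\[
R^0(0)\geq x_k\,\E\left(\ind{A_k>0}\left(f(A{-}e_k)-f(0)\right)\right)\geq x_k\,\P(A_k{>}0,A_j{>}0)\left(f(e_j)-f(0)\right).
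\]
This is positive under the assumption of the theorem, and $\pi(\{0\}){>}0$ by Lemma~\ref{lem-erg}.
\end{proof}

\begin{corollary}\label{cor-poly}
If the system is stable, then
\[
c\prod_{i=1}^N(1+\lambda_it)\leq t,
\]
and the inequality is strict when $N{\geq}2$.
\end{corollary}
\begin{proof}
Let $M_k{=}c\prod_{j\leq k}(1{+}x_jb_j)$, so that $M_0{=}c$ and $M_N{=}M$. The function $M_{k-1}$ is nondecreasing and does not depend on $q_k$, hence $S_kM_{k-1}{=}b_kM_{k-1}$. By Theorem~\ref{DepTheo},
\[
\pi(M_k)=\pi(M_{k-1})+x_k\pi(S_kM_{k-1})\geq(1+\lambda_kt)\,\pi(M_{k-1}),
\]
with a strict inequality for $k{\geq}2$. One concludes with the identity $\pi(M){=}t$.
\end{proof}

\section{The Stability Region}\label{Stab-sec}
We return to the original model, with $N{\geq}2$ and $c{=}1$. For $y{\in}\R_+^N$ and $s{>}0$, define
\[
\Phi_y(s)=\prod_{i=1}^N(1+y_is)\quad\text{and}\quad u_y(s)=\left(\frac{y_is}{1+y_is},\ 1\leq i\leq N\right).
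\]
A direct calculation gives the identity
\begin{equation}\label{root}
r(u_y(s))=\frac{s}{\Phi_y(s)}\,y,
\end{equation}
which is at the basis of the polynomial test of Xie et al.~\cite{XWW}.

\begin{theorem}(Stability Region)\label{StabTheo}
Under Assumption~\ref{asm}, for any $N{\geq}2$, there exists $p{\in}(0,1)^N$ for which the system is stable if and only if $\lambda$ belongs to the set $\cC$ defined by Relation~\eqref{defC}.
\end{theorem}
\begin{proof}
If the system is stable, Corollary~\ref{cor-poly} gives $\Phi_\lambda(t){<}t$. The vector $u_\lambda(t)$ is in $(0,1)^N$ and, by Relation~\eqref{root}, $\lambda_i{<}r_i(u_\lambda(t))$ for all $i$. Hence $\lambda{\in}\cC$.

The converse is classical, see~\cite{TM,RE}. Assume that $\lambda_i{<}r_i(p)$ for all $i$. By monotonicity, $(Q_i(n))$ is dominated by the $i$th queue of the system in which all other queues are infinite. This is a single server queue with i.i.d.\ arrivals of mean $\lambda_i$ and service probability $r_i(p)$, so its distributions are tight. The invariant probability $\nu_p$ of Section~\ref{Mod-sec} is therefore carried by $\N^N$.
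\end{proof}

\subsection*{A Bound for Fixed Transmission Probabilities}
Theorem~\ref{DepTheo} also shows that, for any $N$, the mean-field approximation errs in a definite direction. The set described in the second assertion below is the approximate stability region of Bordenave et al.~\cite{BMP}, which is thus an outer bound.

\begin{corollary}
Assume that the system is stable for some $p{\in}(0,1)^N$.
\begin{enumerate}
\item Equations~\eqref{MF} have a solution such that $0{<}\rho_i{\leq}\Pi(b_i)$ for all $i$.
\item If $p_1{+}\cdots{+}p_N{\leq}1$, there exists $\rho{\in}[0,1]^N$ with $\max_i\rho_i{=}1$ such that, for all $i$, $\lambda_i{<}\rho_ip_i\prod_{j\neq i}(1{-}\rho_jp_j)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Write $u{=}u_\lambda$ and $\Phi{=}\Phi_\lambda$. Theorem~\ref{DepTheo}, with $k{=}i$ and $f{=}\prod_{j\neq i}(1{+}x_jb_j)$, gives
\[
p_i\Pi(b_i)=\frac{x_i\pi(b_if)}{\pi(f)+x_i\pi(b_if)}\geq u_i(t).
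\]
Since $\Phi(0){=}1$ and $\Phi(t){<}t$, there is some $s{\in}(0,t)$ with $\Phi(s){=}s$. By Relation~\eqref{root}, the first assertion holds with $\rho_i{=}u_i(s)/p_i$.

Let $s^*$ be the largest $s$ such that $u(s){\leq}p$. We have just seen that $s^*{\geq}t$. The logarithmic derivative of $s/\Phi(s)$ is $(1{-}\sum_iu_i(s))/s$, which is nonnegative on $(0,s^*]$ when $\sum_ip_i{\leq}1$. Hence $s^*/\Phi(s^*){>}1$, and one can take $\rho_i{=}u_i(s^*)/p_i$.
\end{proof}

\section{The Case of Overloaded Systems}\label{Over-sec}
In this section $N{\geq}2$, $p{\in}[0,1]^N$, and the system is not assumed to be stable. If $\nu$ is an invariant probability on $\overline{\N}^N$, its {\em throughput vector} $d(\nu)$ is defined by
\[
d_i(\nu)=\nu\left(p_ib_i\prod_{j\neq i}(1-p_jb_j)\right).
\]
By Lemma~\ref{lem-incr},
\begin{equation}\label{flow}
d_i(\nu)=\lambda_i\quad\text{if } q_i \text{ is finite $\nu$-almost surely.}
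\end{equation}
For the system started empty, the mean number of departures from queue $i$ in slot $n$ converges to $d_i(\nu_p)$, and $\E(Q_i(n))$ is nondecreasing in $n$. Hence $d(\nu_p){\leq}\lambda$.

\begin{prop}\label{prop-thr}
For any arrival rates and any $p{\in}(0,1)^N$, the throughput vector $d(\nu_p)$ belongs to $\overline{\cC}$.
\end{prop}
\begin{proof}
Let $d{=}d(\nu_p)$ and let $\cZ$ be the deterministic set of the coordinates which are infinite under $\nu_p$. If $\cZ{=}\{1,\ldots,N\}$, then $d{=}r(p)$. Otherwise, the users outside $\cZ$ form a stable system with an external source of collisions, with $c{=}\prod_{j\in\cZ}(1{+}x_j)$. Let $1/t$ be the probability of an idle slot. One has $d_j{=}x_j/t$ for $j{\in}\cZ$, and $d_i{=}\lambda_i$ for $i{\notin}\cZ$. Corollary~\ref{cor-poly} can thus be written as $\Phi_d(t){\leq}t$, and Relation~\eqref{root} gives $d{\leq}r(u_d(t))$.
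\end{proof}

\begin{theorem}(Linear Growth of the Backlog)\label{OverTheo}
Under Assumption~\ref{asm}, if $\lambda{\notin}\overline{\cC}$ then, for any $p{\in}[0,1]^N$ and any initial state in $\N^N$, almost surely,
\[
\liminf_{n\to+\infty}\frac{|Q(n)|}{n}>0.
\]
In particular the system is not stable.
\end{theorem}
\begin{proof}
This is clear if some $p_i$ is $0$, so assume that all of them are positive. Fix $\eta{\in}(0,1)$ such that $\lambda'{=}(1{-}\eta)\lambda$ is not in $\overline{\cC}$. The {\em thinned system} is obtained by discarding each arriving packet independently with probability $\eta$. It satisfies Assumption~\ref{asm}, since thinning preserves each of the three families of distributions.

\medskip
\noindent{\em An invariant probability with infinite coordinates.}
Take a sequence $(p^k)$ of $(0,1)^N$ converging to $p$. By compactness, the probabilities $\nu_{p^k}$ of the thinned system converge, along a subsequence, to some $\nu$. By continuity, $\nu$ is invariant for the thinned system with parameter $p$, and $d(\nu){\leq}\lambda'$. Proposition~\ref{prop-thr} gives $d(\nu){\in}\overline{\cC}$, so that $d(\nu){\neq}\lambda'$. By Relation~\eqref{flow}, the set
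\[
\cZ=\{i:\nu(q_i{=}\infty)>0\}
\]
is not empty.

The state space being countable, $\nu$ is a mixture of the invariant probabilities of positive recurrent classes, and the set of infinite coordinates is constant on each class. Fix $i{\in}\cZ$. The throughput of user $i$ is $\lambda_i'$ on the classes where $q_i$ is finite, and its average over all classes is at most $\lambda'_i$. Hence there is a class of positive $\nu$-measure on which $q_i{=}\infty$ and this throughput is at most $\lambda'_i$. Let $y^i$ be a state of this class, and let $y$ be the coordinatewise maximum of the $y^i$, $i{\in}\cZ$. The infinite coordinates of $y$ are exactly those of $\cZ$.

\medskip
\noindent{\em Escape with positive probability.}
Let $(Y(n))$ be the original system started from $y$. For $i{\in}\cZ$, it dominates the thinned system started from $y^i$, and queue $i$ is infinite in both of them. Any departure from queue $i$ for $(Y(n))$ is thus also a departure for this thinned system. By the ergodic theorem, the variables
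\[
\Sigma_i(n)\steq{def}\sum_{k=0}^{n-1}\left(A_i(k)-D_i(Y(k),\xi(k))\right),\qquad i\in\cZ,
\]
satisfy $\liminf_n\Sigma_i(n)/n{\geq}\lambda_i{-}\lambda_i'{>}0$ almost surely. There is therefore an integer $\ell$ such that the event
\[
\mathcal{E}=\left\{\ell+\Sigma_i(n)\geq1 \text{ for all } n\geq0 \text{ and all } i\in\cZ\right\}
\]
has positive probability. Let $y^\circ{\in}\N^N$ be obtained from $y$ by replacing its infinite coordinates by $\ell$, and start $(Q(n))$ from $y^\circ$. By induction on $n$, on the event $\mathcal{E}$, one has $Q_i(n){=}\ell{+}\Sigma_i(n)$ for $i{\in}\cZ$ and $Q_j(n){=}Y_j(n)$ for $j{\notin}\cZ$. If $\Gamma$ denotes the event of the statement of the theorem, this shows that $\P_{y^\circ}(\Gamma){>}0$.

\medskip
\noindent{\em Almost sure escape.}
Start from the empty state and consider a sequence of slots in which $\xi_i{=}1$ and $A_i{\geq}1$ for all $i$. Since $N{\geq}2$, there is no departure in these slots. A state larger than $y^\circ$ is thus reached with positive probability. By monotonicity,
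\[
\inf_{q\in\N^N}\P_q(\Gamma)=\P_0(\Gamma)>0.
\]
By the Markov property, $\P(\Gamma\mid Q(0),\ldots,Q(n)){=}\P_{Q(n)}(\Gamma)$, and this martingale converges almost surely to the indicator function of $\Gamma$. It is bounded below by $\P_0(\Gamma)$, hence $\Gamma$ has probability $1$. The theorem is proved.
\end{proof}

Theorems~\ref{StabTheo} and~\ref{OverTheo} show that the closure of the stability region is $\overline{\cC}$, whether or not the values $0$ and $1$ are allowed for the transmission probabilities. This is the Aloha stability conjecture, for Bernoulli, Poisson or geometric arrivals.

\medskip
\noindent{\bf Remarks}
\begin{enumerate}
\item The specific form of the arrivals enters the proof of Relation~\eqref{dep} through Lemma~\ref{lem-batch}: after the removal of some packets, a batch is a mixture of convolution factors of the distribution of $A$. This property fails for some distributions, for example when packets arrive only in pairs. No claim is made here for arbitrary batch sizes, or for arrivals which are dependent in time.
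\item The set determined in this paper is the union, over $p$, of the sets of stable arrival rates. For a given $p$, only necessary conditions are obtained.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{Abramson}
N.~Abramson, \emph{The ALOHA system: another alternative for computer communications}, Proceedings of the AFIPS Fall Joint Computer Conference, vol.~37, 1970, pp.~281--285.

\bibitem{Ana}
V.~Anantharam, \emph{The stability region of the finite-user slotted ALOHA protocol}, IEEE Transactions on Information Theory \textbf{37} (1991), no.~3, 535--540.

\bibitem{BMP}
C.~Bordenave, D.~McDonald, and A.~Prouti\`ere, \emph{Asymptotic stability region of slotted Aloha}, IEEE Transactions on Information Theory \textbf{58} (2012), no.~9, 5841--5855, arXiv:0809.5023.

\bibitem{EH}
A.~Ephremides and B.~Hajek, \emph{Information theory and communication networks: an unconsummated union}, IEEE Transactions on Information Theory \textbf{44} (1998), no.~6, 2416--2434.

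\bibitem{Harris}
T.~E. Harris, \emph{A correlation inequality for Markov processes in partially ordered state spaces}, Annals of Probability \textbf{5} (1977), no.~3, 451--454.

\bibitem{HB}
J.~Hsu and P.~J. Burke, \emph{Behavior of tandem buffers with geometric input and Markovian output}, IEEE Transactions on Communications \textbf{24} (1976), no.~3, 358--361.

\bibitem{KM}
S.~C. Kompalli and R.~R. Mazumdar, \emph{On the stability of finite queue slotted Aloha protocol}, IEEE Transactions on Information Theory \textbf{59} (2013), no.~10, 6357--6366.

\bibitem{Loynes}
R.~M. Loynes, \emph{The stability of a queue with non-independent inter-arrival and service times}, Proceedings of the Cambridge Philosophical Society \textbf{58} (1962), 497--520.

\bibitem{LE06}
J.~Luo and A.~Ephremides, \emph{On the throughput, capacity, and stability regions of random multiple access}, IEEE Transactions on Information Theory \textbf{52} (2006), no.~6, 2593--2607.

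\bibitem{LE99}
W.~Luo and A.~Ephremides, \emph{Stability of $N$ interacting queues in random-access systems}, IEEE Transactions on Information Theory \textbf{45} (1999), no.~5, 1579--1587.

\bibitem{MM}
J.~L. Massey and P.~Mathys, \emph{The collision channel without feedback}, IEEE Transactions on Information Theory \textbf{31} (1985), no.~2, 192--204.

\bibitem{RE}
R.~R. Rao and A.~Ephremides, \emph{On the stability of interacting queues in a multiple-access system}, IEEE Transactions on Information Theory \textbf{34} (1988), no.~5, 918--930.

\bibitem{Szp}
W.~Szpankowski, \emph{Stability conditions for some distributed systems: buffered random access systems}, Advances in Applied Probability \textbf{26} (1994), no.~2, 498--515.

\bibitem{TM}
B.~S. Tsybakov and V.~A. Mikhailov, \emph{Ergodicity of a slotted ALOHA system}, Problemy Peredachi Informatsii \textbf{15} (1979), no.~4, 73--87.

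\bibitem{XWW}
N.~Xie, J.~M. Walsh, and S.~Weber, \emph{Properties of an Aloha-like stability region}, IEEE Transactions on Information Theory \textbf{63} (2017), doi:10.1109/TIT.2016.2640302, arXiv:1408.3469.

\end{thebibliography}

\end{document}
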